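\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\thalf}{\tfrac{1}{2}}
\newcommand{\summ}{\mathop{{\sum}^{\star}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{On an unbalanced fourth moment of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the mean of $L(\frac12,\chi)^3\overline{L(\frac12,\chi)}$ over the characters to a single prime modulus. Unlike the usual fourth moment, this product has a root number that oscillates with $\chi$. The main ingredient is a bound for long bilinear forms with hyper-Kloosterman sums that goes beyond the large sieve.
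\end{abstract}

\maketitle

\section{Introduction}

The fourth moment of Dirichlet $L$-functions was evaluated by Heath-Brown \cite{hb}. For prime $q$ his result reads
\begin{align}
\label{fourth} \frac{1}{\varphi^*(q)}\summ_{\chi\bmod q}|L(\thalf,\chi)|^4=\frac{(\log q)^4}{2\pi^2}+O\big((\log q)^3\big),
\end{align}
where the sum runs over the $\varphi^*(q)$ primitive characters. Soundararajan \cite{sou} obtained an asymptotic for all moduli. For prime $q$, Young \cite{you} found the lower order terms with a power saving. Blomer, Fouvry, Kowalski, Michel and Mili\'cevi\'c \cite{bfkmm} then replaced $L(\frac12,\chi)^2$ by the twisted $L$-function of a cusp form, and Kowalski, Michel and Sawin \cite{kms} replaced its conjugate as well.

In each of these moments, $\chi$ and $\overline\chi$ occur with the same degree. The Gauss sums in the functional equation therefore cancel, and the problem becomes one about the congruences $m\equiv\pm n\bmod q$. Moments in which the Gauss sums survive have been evaluated in degrees two and three; see Berta and zur Verth \cite{bv}, Zacharias \cite{zac}, and Fouvry, Kowalski, Michel and Sawin \cite{fkms}. In degree four they have been treated with an additional average over the modulus, as in the work of Radziwi\l\l\ and Yang \cite{ry}.

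We consider the fourth moment with a single conjugated factor, for an individual prime $q$. As far as we know, the best available estimate for it is the bound $O((\log q)^4)$ implied by \eqref{fourth}. We obtain an asymptotic formula.

\begin{theorem}\label{main}
For $q$ an odd prime and any $\epsilon>0$, we have
\begin{align}
\label{main-asymp} \frac{1}{\varphi^*(q)}\summ_{\chi\bmod q}L(\thalf,\chi)^3\,\overline{L(\thalf,\chi)}=\frac{(\log q)^3}{6}+O_\epsilon\big((\log q)^{\frac52+\epsilon}\big).
\end{align}
The same formula holds for the mean over the odd primitive characters and, if $q>3$, for the mean over the even ones.
\end{theorem}

The recipe of \cite{cfkrs} suggests that the left side of \eqref{main-asymp} is a cubic polynomial in $\log q$ up to a power saving. We do not obtain the lower order terms. The summand equals $|L(\frac12,\chi)|^4$ times the root number of $\chi$. So the theorem says that, under the weight $|L(\frac12,\chi)|^4$, the root number has a bias towards $+1$: its mean is asymptotic to $\pi^2/(3\log q)$.

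The proof rests on a new estimate for the hyper-Kloosterman sums
\[
\Kl_r(n;q)=q^{-\frac{r-1}{2}}\sum_{\substack{y_1,\dots,y_r\bmod q\\ y_1\cdots y_r\equiv n\bmod q}}e\Big(\frac{y_1+\dots+y_r}{q}\Big),\qquad e(x)=e^{2\pi i x}.
\]
For a finite sequence $\alpha$, put $\|\alpha\|_*=(\sum_m d(m)|\alpha_m|^2)^{1/2}$, where $d$ is the divisor function.

\begin{theorem}\label{bilinear}
There is an absolute constant $\eta>0$ with the following property. Let $r\ge3$, let $q$ be an odd prime, let $q\nmid c$ and let $1\le H\le q$. For any complex numbers $\alpha_m,\beta_n$, we have
\[
\sum_{m,n\le q/H}\alpha_m\beta_n\Kl_r(cmn;q)\ll_r q^{\frac12}\exp\Big(-\frac{\eta(\log H)^2}{\log q\,\log\log q}\Big)\|\alpha\|_*\|\beta\|_*.
\]
\end{theorem}

Without the exponential factor this is the large sieve bound, which follows from orthogonality of characters. The estimates of \cite{kms} improve on the large sieve when both variables have length near $q^{1/2}$, whereas we need lengths close to $q$. For $r=2$, Shkredov \cite{shk} used growth in $SL_2(\FF_q)$ to save a power of $q$ for all lengths up to $q^{1-\epsilon}$; see also \cite{esw}. That argument is specific to classical Kloosterman sums.

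Theorem \ref{main} also evaluates an Estermann function of order four. Let $\mathcal D(s,\frac1q)$ be the meromorphic continuation of $\sum_{n\ge1}d_4(n)e(n/q)n^{-s}$. Expanding $e(n/q)$ in characters gives
\[
\mathcal D(\thalf,\tfrac1q)=\frac1{q-1}\summ_{\chi\bmod q}\tau(\overline\chi)L(\thalf,\chi)^4+O(q^{-\frac12}),
\]
where $\tau$ is the Gauss sum. The functional equation and Theorem \ref{main}, for each parity, then show that $\mathcal D(\frac12,\frac1q)\sim\frac{1+i}{12}\,q^{1/2}(\log q)^3$.

\section{Sketch}

Write each $L$-value as an integral over $x$ of a smooth character sum of length $q^{1/2}e^{x}$. The moment becomes the integral of a symmetric function $E(x_1,\dots,x_4)$ over a cube of side about $\log q$. The functional equation may be applied to each of the four sums separately, and this gives several expressions for $E$.

In one of them, $E$ counts solutions of $n_1n_2n_3\equiv\pm n_4\bmod q$, and the product of the four lengths is $q^2e^{x_1+x_2+x_3-x_4}$. If one coordinate exceeds the sum of the other three, this count is elementary, and its diagonal terms give the main term. What remains is a cone on which all the sums $x_i+x_j$ are non-negative. There we use another expression, which is roughly
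\begin{align}
\label{rough} \frac1{\sqrt q}\sum_{n_i\sim q^{1/2}e^{-x_i}}\frac{\Kl_3(n_1n_2n_3n_4;q)}{\sqrt{n_1n_2n_3n_4}}.
\end{align}
After the variables are grouped in pairs, the large sieve bounds \eqref{rough} by a power of $\log q$. Theorem \ref{bilinear} shows that it is negligible once both pairs are shorter than $qe^{-J}$, where $J\approx(\log q)^{1/2+\epsilon}$.

Theorem \ref{bilinear} is proved in two steps. We first bound a high moment of the singular values of the matrix $q^{-1/2}\Kl_r(cmn;q)$ restricted to an interval. For $r=2$, such moments were studied by Pascadi \cite{pas} and by Blomer and Pascadi \cite{bp} through the characters of $SL_2$. For $r\ge3$ they lead to exponential sums in many variables, which turn out to be non-degenerate for their Newton polyhedra. This does not show that the largest singular value is small, but it shows that few singular values are large. We then replace $(m,n)$ by $(\delta m,Pn/\delta)$, where $\delta$ runs over the divisors of a product $P$ of many small primes. In this way one large bilinear form produces many large singular values. Playing a trace bound against a multiplicity bound is an idea familiar from the work of Sarnak and Xue \cite{sx}.

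This leaves a tube of radius $O(J)$ around each of the four edges of the cone. Following the example of \cite{hb,sou}, one would like to discard this thin region using only a mean value estimate. But each box of side $J$ then contributes $J^3\log q$, and the total over the tubes just exceeds the main term. So we factor a prime out of one variable and move it to the other side of the bilinear form, in the spirit of K\'atai \cite{kat} and of Matom\"aki and Radziwi\l\l\ \cite{mr}. This brings Theorem \ref{bilinear} back into play. The integers with no suitable prime factor are sparse enough for the sum over the boxes to converge.

\section{Proof of Theorem \ref{main}}

\subsection{Preliminaries}

We may assume that $q$ is large. Fix $0<\epsilon<\frac1{10}$ and put
\[
\LL=\log q,\qquad R=\lfloor\LL^{\frac12-\epsilon}\rfloor,\qquad J=\frac{\LL}{2R}.
\]
Thus $J\asymp\LL^{\frac12+\epsilon}$ and $\sqrt q=e^{RJ}$. Implied constants may depend on $\epsilon$. We call a quantity \emph{negligible} if it is $O_A(\LL^{-A})$ for every $A$. Since $\epsilon$ is arbitrary, it is enough to prove Theorem \ref{main} with the error term $O(\LL J^3)$.

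Fix $\kappa\in\{0,1\}$. For a function $F$ of a character, write
\[
\EE\,F=\frac2{q-1}\summ_{\substack{\chi\bmod q\\ \chi(-1)=(-1)^\kappa}}F(\chi).
\]
The root number of such a character is $\omega_\chi=i^{-\kappa}q^{-1/2}\tau(\chi)$. Let $W(y)=c_\kappa y^{\frac12+\kappa}e^{-\pi y^2}$, with $c_\kappa$ chosen so that $\int_0^\infty W(y)\frac{dy}y=1$, and let $\widetilde W$ be its Mellin transform. For real $x$, define
\[
\theta(x,\chi)=\sum_{n\ge1}\frac{\chi(n)}{\sqrt n}\,W\Big(\frac n{\sqrt q\,e^x}\Big).
\]
If $|x|\le\LL$, we may truncate this sum at $n\le\sqrt q\,e^x\LL$ with an error $O(q^{-100})$. The transformation law of theta series \cite[Chapter 9]{dav} states that
\begin{align}
\label{fe} \theta(x,\chi)=\omega_\chi\,\theta(-x,\overline\chi).
\end{align}
In particular $\theta(x,\chi)\ll q^{1/4}$ for all $x$, and $\theta(x,\chi)\ll\exp(-e^{t})$ when $|x|=\frac12\LL+t$ with $t\ge0$. We have
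\[
\int_{\mathbb R}\theta(x,\chi)e^{-sx}dx=q^{s/2}\,\widetilde W(s)L(\thalf+s,\chi)
\]
for $\Re s>\frac12$, and hence also at $s=0$. It follows that
\begin{align}
\label{goal} \EE\,L(\thalf,\chi)^3\overline{L(\thalf,\chi)}=\int_{\mathcal Q}E(\bx)\,d\bx+O(1),\qquad E(\bx):=\EE\,\overline{\omega_\chi}\prod_{i=1}^4\theta(x_i,\chi),
\end{align}
where $\mathcal Q=[-(R+1)J,(R+1)J]^4$. The function $E$ is symmetric in its four variables, and \eqref{fe} gives
\begin{align}
\label{form1} E(\bx)&=\EE\,\theta(x_1,\chi)\theta(x_2,\chi)\theta(x_3,\chi)\theta(-x_4,\overline\chi),\\
\label{form2} E(\bx)&=\EE\,\omega_\chi^3\prod_{i=1}^4\theta(-x_i,\overline\chi).
\end{align}

For a matrix $A$, let $\|A\|_{(p)}$ be the $\ell^p$ norm of its singular values. These norms satisfy H\"older's inequality. The norm $\|A\|_{(2)}$ is the $\ell^2$ norm of the entries, and $\|A\|_{(\infty)}$ is the operator norm.

\subsection{Some known bounds}

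For a Laurent polynomial $f$ in $n$ variables over $\FF_q$, let $\Delta\subset\mathbb R^n$ be the convex hull of the origin and the exponents occurring in $f$. For a face $\sigma$ of $\Delta$, let $f_\sigma$ be the sum of the terms of $f$ with exponent in $\sigma$.

\begin{lemma}\label{newton}
Suppose that $\Delta$ has dimension $n$. Suppose also that, for each face $\sigma$ not containing the origin, the partial derivatives of $f_\sigma$ have no common zero in $(\overline{\FF}_q^\times)^n$. Then
\[
\Big|\sum_{z\in(\FF_q^\times)^n}e\Big(\frac{f(z)}q\Big)\Big|\le n!\,\vol(\Delta)\,q^{n/2}.
\]
\end{lemma}
\proof
This is due to Adolphson and Sperber \cite{as} and, in every characteristic, to Denef and Loeser \cite[Theorem 1.3]{dl}.
\endproof

\begin{lemma}\label{elementary}
\textup{(i)} There is an absolute constant $B$ such that
\[
d(m)^2\ll\sum_{b\mid m,\ b\le m^{1/16}}d(b)^B.
\]
\textup{(ii)} If $2\le y\le z\le X$, the number of integers up to $X$ with no prime factor in $(y,z]$ is $O(X\log y/\log z)$.
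\end{lemma}
\proof
Part (i) is a case of Landreau's inequality \cite{lan}. Part (ii) is the upper bound sieve \cite[Theorem 2.2]{hr}.
\endproof

\subsection{A new bound}

In this subsection we prove Theorem \ref{bilinear}. Fix $r\ge3$. For $a\in\FF_q^\times$, let $U$ be the symmetric matrix indexed by $\FF_q^\times$ with entries
\[
U(x,y)=q^{-\frac12}\Kl_r(axy;q).
\]
It sends a character $\chi$ to $q^{-r/2}\tau(\chi)^r\overline\chi(a)\,\overline\chi$. Therefore $\|U\|_{(\infty)}\le1$, and both $UU^*$ and $U^*U$ differ from the identity by a matrix of rank one and norm at most $1$. Let $\Psi_h$ be the diagonal matrix with entries $e(hx/q)$. For $\ell\ge1$ and $\mathbf h\in\FF_q^{2\ell}$, put
\[
T(\mathbf h)=\tr\big(\Psi_{h_1}U\Psi_{h_2}U^*\cdots\Psi_{h_{2\ell-1}}U\Psi_{h_{2\ell}}U^*\big).
\]
Trivially $|T(\mathbf h)|\le q$.

\begin{lemma}\label{reduced}
If all the $h_i$ are non-zero, then $|T(\mathbf h)|\le(2r+2)^{2r\ell}$.
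\end{lemma}
\proof
We open the trace and the hyper-Kloosterman sums. The variables are $x_i$ and $y_{i,j}$ in $\FF_q^\times$, for $i$ modulo $2\ell$ and $1\le j\le r-1$, so there are $n=2r\ell$ of them. We find that $T(\mathbf h)=q^{-n/2}\sum e(f/q)$, where
\[
f=\sum_ih_ix_i+\sum_i(-1)^{i+1}\big(y_{i,1}+\dots+y_{i,r-1}+z_i\big),\qquad z_i=\frac{ax_ix_{i+1}}{y_{i,1}\cdots y_{i,r-1}}.
\]
Every variable occurs as a monomial of $f$, so $\Delta$ has dimension $n$. Moreover $\Delta$ lies in the $\ell^1$ ball of radius $r+1$, so that $n!\vol(\Delta)\le(2r+2)^n$.

Let $\sigma$ be a face not containing the origin. There is a linear form $v$ with $v\le1$ on $\Delta$ and with equality exactly on $\sigma$. We evaluate $v$ on a monomial by evaluating it on the exponent. Suppose that $f_\sigma$ has a critical point in $(\overline\FF_q^\times)^n$ and that some $z_i$ occurs in $f_\sigma$. The variable $y_{i,j}$ appears only in the monomials $y_{i,j}$ and $z_i$. Since $\partial f_\sigma/\partial y_{i,j}$ vanishes at the critical point, the monomial $y_{i,j}$ must also occur in $f_\sigma$, for every $j$. But then
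\[
1=v(z_i)=v(x_i)+v(x_{i+1})-(r-1)\le3-r\le0,
\]
which is absurd. If no $z_i$ occurs, then $f_\sigma$ is a non-zero linear form and has no critical point. So Lemma \ref{newton} applies.
\endproof

\begin{lemma}\label{words}
We have $|T(\mathbf h)|\le(2r+2)^{2r\ell}+\ell$, unless $\{1,\dots,2\ell\}$ can be partitioned into $\ell+1$ non-empty sets on each of which the $h_i$ sum to zero.
\end{lemma}
\proof
Regard $h_1,\dots,h_{2\ell}$ as letters arranged on a circle. If $\ell\ge2$ and $h_i=0$, we replace the product $U\Psi_0U^*$ or $U^*\Psi_0U$ at that place by the identity. This changes the trace by at most $1$, since the two matrices differ by one of rank at most one and norm at most $1$. The result is a trace of the same shape with $2\ell-2$ letters: $h_i$ is deleted, and its two neighbours are replaced by their sum.

We repeat this as long as possible. If we reach a word with no zero letter, we apply Lemma \ref{reduced}. Otherwise, after $\ell-1$ steps we reach a word with two letters $0$ and $h$. Its trace is within $1$ of $\tr\Psi_h$, which is $-1$ if $h\ne0$. If $h=0$, then the $\ell-1$ deleted letters and the last two letters are vanishing sums of the original $h_i$, over sets that partition the indices.
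\endproof

\begin{lemma}\label{schatten}
Let $q$ be large and $\exp(\sqrt{\log q})\le H\le q$. Let $U_0$ be the submatrix of $U$ with $1\le x,y\le qH^{-1/2}$. There is a positive integer $\ell\ll\log q/\log H$ such that $\|U_0\|_{(2\ell)}\ll_r1$.
\end{lemma}
\proof
Put $G=\lfloor\frac12H^{1/2}\rfloor$ and $\ell=\lceil2\log q/\log G\rceil$. Then $\ell\ll\sqrt{\log q}$, and so $(\ell+1)^4\le G$. Let $\Phi$ be the diagonal matrix with entries
\[
\Phi(x)=\Big|\frac1G\sum_{g=1}^Ge\Big(\frac{gx}q\Big)\Big|^2=\sum_{h\bmod q}\nu(h)e\Big(\frac{hx}q\Big).
\]
Here $\nu$ is a probability measure on $\FF_q$ with $\nu(h)\le1/G$ for all $h$. We have $\Phi(x)\ge4/\pi^2$ for $1\le x\le q/(2G)$, and hence
\[
\|U_0\|_{(2\ell)}\le\frac{\pi^2}4\|\Phi^{\frac12}U\Phi^{\frac12}\|_{(2\ell)}.
\]
On the other hand,
\[
\|\Phi^{\frac12}U\Phi^{\frac12}\|_{(2\ell)}^{2\ell}=\tr\big((\Phi U\Phi U^*)^\ell\big)=\sum_{\mathbf h}\nu(h_1)\cdots\nu(h_{2\ell})T(\mathbf h).
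\]
There are at most $(\ell+1)^{2\ell}$ partitions as in Lemma \ref{words}. For each of them, the $\ell+1$ sums involve disjoint sets of variables, so they all vanish with probability at most $G^{-\ell-1}$. The exceptional $\mathbf h$ therefore contribute at most $q(\ell+1)^{2\ell}G^{-\ell}\le qG^{-\ell/2}\le1$. The whole sum is at most $(2r+2)^{2r\ell}+\ell+1$, and the lemma follows on taking $2\ell$-th roots.
\endproof

\begin{proof}[Proof of Theorem \ref{bilinear}]
Let $S$ be the bilinear form. We may assume that $q$ is large and that $H\ge\exp(\sqrt{\log q})$, since otherwise the theorem follows from $\|U\|_{(\infty)}\le1$. (Terms with $q\mid mn$ occur only for $H=1$, and are harmless because $|\Kl_r(0;q)|\le1$.)

Let $k$ be the largest integer for which the product $P$ of the first $k$ primes is at most $H^{1/2}$. Then $k\gg\log H/\log\log q$. Set $\alpha_t=\beta_t=0$ unless $t$ is an integer in $[1,q/H]$, and define a matrix $C$ by
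\[
C(x,y)=\sum_{\delta\mid P}\alpha_{x/\delta}\,\beta_{y\delta/P},\qquad1\le x,y\le qH^{-\frac12}.
\]
Take $a=cP^{-1}$ in the definition of $U$. If $(x,y)=(\delta m,Pn/\delta)$, then $axy\equiv cmn\bmod q$. Hence
\begin{align}
\label{amplify} 2^kq^{-\frac12}S=\sum_{x,y}U_0(x,y)C(x,y).
\end{align}

The matrix $C$ is a sum of $2^k$ matrices of rank at most one, so $\|C\|_{(1)}\le2^k\|\alpha\|_*\|\beta\|_*$. Next let $(x,y)=(\delta m,Pn/\delta)$, and consider the divisors $\delta'$ of $P$ with $\delta'\mid x$ and $(P/\delta')\mid y$. A prime factor of $P$ that does not divide $mn$ divides $\delta'$ if and only if it divides $\delta$. So there are at most $d(m)d(n)$ such $\delta'$, and Cauchy's inequality gives
\[
\|C\|_{(2)}^2\le\sum_{\delta\mid P}\sum_{m,n}d(m)d(n)|\alpha_m\beta_n|^2=2^k\|\alpha\|_*^2\|\beta\|_*^2.
\]
Let $\ell$ be as in Lemma \ref{schatten}, and let $\frac1p=1-\frac1{2\ell}$. By H\"older's inequality, \eqref{amplify} is bounded in absolute value by
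\[
\|U_0\|_{(2\ell)}\|C\|_{(p)}\ll_r\|C\|_{(1)}^{1-\frac1\ell}\|C\|_{(2)}^{\frac1\ell}\le2^{k-\frac k{2\ell}}\|\alpha\|_*\|\beta\|_*.
\]
Since $k/\ell\gg(\log H)^2/(\log q\log\log q)$, the theorem follows.
\end{proof}

We will use the theorem in the following form.

\begin{lemma}\label{use}
Let $A(\chi)=\sum_m\alpha_m\chi(m)$ and $B(\chi)=\sum_m\beta_m\chi(m)$ have length at most $qe^{-J}$, with $\alpha_m,\beta_m\ll d_3(m)m^{-1/2}$. Then $\EE\,\omega_\chi^3A(\overline\chi)B(\overline\chi)$ is negligible.
\end{lemma}
\proof
For $q\nmid n$, orthogonality of characters gives
\[
\EE\,\omega_\chi^3\,\overline\chi(n)=i^{-3\kappa}q^{-\frac12}\big(\Kl_3(n;q)+(-1)^\kappa\Kl_3(-n;q)\big)+O(q^{-\frac52}).
\]
The error term comes from the principal character and contributes $O(q^{-1})$ in total. We have $\|\alpha\|_*\|\beta\|_*\ll\LL^{18}$. Theorem \ref{bilinear} with $H=e^J$ saves a factor $\exp(\eta J^2/(\LL\log\LL))$, which exceeds every power of $\LL$.
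\endproof

\subsection{The case of a short congruence}

Put $N_i=\sqrt q\,e^{x_i}$ for $i\le3$ and $N_4=\sqrt q\,e^{-x_4}$. Define
\[
D(\bx)=\sum_{n_1,n_2,n_3\ge1}\frac1{n_1n_2n_3}W\Big(\frac{n_1}{N_1}\Big)W\Big(\frac{n_2}{N_2}\Big)W\Big(\frac{n_3}{N_3}\Big)W\Big(\frac{n_1n_2n_3}{N_4}\Big).
\]
Since $\sum_nn^{-1}W(n/N)\ll1$ for all $N>0$, we have $0\le D(\bx)\ll1$. Let
\[
\mathcal R=\{\bx\in\mathcal Q:\ x_1,x_2,x_3\le x_4,\ \ x_1+x_2+x_3\le x_4-J\}.
\]

\begin{lemma}\label{short}
For $\bx\in\mathcal R$, the difference $E(\bx)-D(\bx)$ is negligible.
\end{lemma}
\proof
Put $X=N_1N_2N_3N_4$, so that $X\le q^2e^{-J}$. We use \eqref{form1} and truncate the sums at $n_i\le N_i\LL$. Adding the principal character costs $O(X^{1/2}/q)$, which is negligible. Orthogonality then imposes $n_1n_2n_3\equiv\pm n_4\not\equiv0\bmod q$. The terms with $n_1n_2n_3=n_4$ give $D(\bx)+O(q^{-1})$.

Let $M=N_1N_2N_3\LL^3$ and $N=N_4\LL$, and note that $M\le q^4$. Since $W(y)\ll y^{1/2}$, the other terms contribute $O(X^{-1/2}\Sigma)$, where $\Sigma$ is the sum of $d_3(m)$ over the solutions of
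\[
m=\pm n+kq,\qquad 1\le m\le M,\quad 1\le n\le N,\quad 0<|k|\le K:=2\max(M,N)/q.
\]
There are $O(MN/q)$ solutions. If $MN<q^{3/2}$, the bound $d_3(m)\ll q^{1/8}$ therefore gives $X^{-1/2}\Sigma\ll q^{-1/8}\LL^4$.

Now let $MN\ge q^{3/2}$. We claim that for $b\le q^{1/4}$ there are $O(MN/(bq))$ solutions with $b\mid m$. If $M\le N$, this follows by choosing $m$ and $k$. If $M>N$, we choose $n$ and $k$ subject to $kq\equiv\mp n\bmod b$. As $NK\ge q^{1/2}\ge b^2$, the longer of the two ranges has length at least $b$, and the congruence fixes the corresponding variable modulo $b$. This proves the claim. Using $d_3(m)\le d(m)^2$ and Lemma \ref{elementary}(i), we get
\[
X^{-\frac12}\Sigma\ll\frac{MN}{qX^{1/2}}\sum_{b\le q^{1/4}}\frac{d(b)^B}b\ll\LL^{O(1)}e^{-J/2},
\]
which is negligible.
\endproof

\begin{lemma}\label{mainterm}
We have $\int_{\mathcal R}D(\bx)\,d\bx=\frac1{24}\LL^3+O(\LL^2J)$.
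\end{lemma}
\proof
Write $n_4=n_1n_2n_3$, and substitute $e^{\xi_i}=n_i/N_i$ in each term of $D$. Thus
\[
x_i=\log n_i-\thalf\LL-\xi_i\quad(i\le3),\qquad x_4=\thalf\LL-\log n_4+\xi_4,
\]
and the integral equals
\[
\int_{\mathbb R^4}\prod_{i=1}^4W(e^{\xi_i})\sum_{\substack{n_1,n_2,n_3\ge1\\ \bx\in\mathcal R}}\frac1{n_1n_2n_3}\,d\xi.
\]
The inner sum is $O((\LL+\max_i|\xi_i|)^3)$, and $W(e^\xi)\ll e^{-|\xi|/2}$. So we may restrict to $\max_i|\xi_i|\le J$ with negligible error.

The conditions $x_i\le x_4$ read $n_in_4\le qe^{\xi_i+\xi_4}$ for $i\le3$. They imply that $\bx\in\mathcal Q$. Multiplying them gives $n_4^4\le q^3e^{6J}$, whence
\[
x_1+x_2+x_3-x_4\le2\log n_4-2\LL+4J\le-\thalf\LL+7J\le-J.
\]
So these three conditions are equivalent to $\bx\in\mathcal R$. Comparison with an integral shows that the inner sum is $V\LL^3+O(\LL^2J)$, where $V$ is the volume of the set
\[
\{(t_1,t_2,t_3):\ 0\le t_i\le1-t_1-t_2-t_3\ \text{ for } i\le3\}.
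\]
This is the part of the standard simplex on which the fourth barycentric coordinate is the largest, so $V=\frac14\cdot\frac16$. Finally, $\int_{\mathbb R}W(e^\xi)\,d\xi=1$.
\endproof

\subsection{The case of two short pairs}

Let $I_k=[kJ,(k+1)J)$. Up to a null set, $\mathcal Q$ is the union of the boxes $I_{k_1}\times\dots\times I_{k_4}$ with $-R-1\le k_i\le R$. We call a box \emph{exceptional} if, after a permutation of the coordinates,
\begin{align}
\label{exceptional} k_1=-k\le0\qquad\text{and}\qquad|k_j-k|\le6\quad(j=2,3,4).
\end{align}
There are $O(1)$ such boxes for each $0\le k\le R+1$. Their union $\mathcal B$ is symmetric and has volume $O(RJ^4)=O(\LL J^3)$.

\begin{lemma}\label{generic}
We have $\int_{\mathcal Q\setminus\mathcal B}E(\bx)\,d\bx=\frac16\LL^3+O(\LL J^3)$.
\end{lemma}
\proof
Let $\bx\in\mathcal Q\setminus\mathcal B$ have $x_4$ as its largest coordinate, and suppose that $\bx\notin\mathcal R$. We show that $E(\bx)$ is negligible. We may assume that $x_1\le x_2\le x_3\le x_4$. Then
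\begin{align}
\label{cone} x_1+x_2>x_4-x_3-J\ge-J\qquad\text{and}\qquad x_4-x_1<x_2+x_3+J.
\end{align}
Suppose that $x_1+x_4<2J$ or $x_2+x_3<2J$. In either case $x_1<J$. In either case also $x_1+x_4<5J$, by the second inequality of \eqref{cone} if necessary. Hence $-J<x_1+x_j<5J$ for $j=2,3,4$, and the box containing $\bx$ satisfies \eqref{exceptional}. This is a contradiction.

So $x_1+x_4\ge2J$ and $x_2+x_3\ge2J$. In \eqref{form2}, we group the first factor with the fourth and the second with the third. After truncation, both products have length at most $qe^{-2J}\LL^2\le qe^{-J}$. By Lemma \ref{use}, $E(\bx)$ is negligible.

By symmetry and Lemma \ref{short}, the integral in question is $4\int_{\mathcal R\setminus\mathcal B}D(\bx)\,d\bx+O(1)$. As $D$ is bounded, the result follows from Lemma \ref{mainterm}.
\endproof

\subsection{The case of an exceptional box}

For $-R-1\le k\le R$, put
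\[
\Theta_k(\chi)=\int_{I_k}\theta(-x,\chi)\,dx=\sum_{n\ge1}\frac{\chi(n)w_k(n)}{\sqrt n},\qquad w_k(n)=\int_{I_k}W\Big(\frac{ne^x}{\sqrt q}\Big)dx.
\]
We have $0\le w_k\le1$, and the sum may be truncated at $\sqrt q\,e^{-kJ}\LL$. Given an integer $K\ge20$, we call an integer \emph{sifted} if it has no prime factor in $(e^{10J},e^{KJ}]$. Let $\Theta_k^\flat$ be the part of $\Theta_k$ supported on sifted integers.

\begin{lemma}\label{energy}
We have $\EE|\Theta_k|^4\ll\LL J^3$. If $k\ge0$ and $4K\le R-k-1$, then $\EE|\Theta_k^\flat|^4\ll\LL J^3K^{-2}$.
\end{lemma}
\proof
By \eqref{fe} we have $|\Theta_k|=|\Theta_{-k-1}|$, so we may assume throughout that $k\ge0$. Put $Z=e^{(R-k-1)J}$. Since $(1+y)W(y)\ll\min(y,1/y)^{1/2}$, we have
\[
\Big(1+\frac n{\sqrt q}\Big)w_k(n)\ll\rho(n):=\min\Big(1,\frac nZ,\frac{Ze^J}n\Big)^{\frac12}.
\]
Uniformly for $a\ge1$,
\begin{align}
\label{rho} \sum_{b\ge1}\frac{\rho(ab)}b\ll J.
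\end{align}

Orthogonality and Cauchy's inequality give $\EE|\sum_mc_m\chi(m)|^2\ll\sum_m(1+m/q)^2|c_m|^2$ for any coefficients $c_m$. We apply this to $\Theta_k^2$. Every solution of $n_1n_2=n_3n_4$ has the form $(ab,cg,ac,bg)$, so
\[
\EE|\Theta_k|^4\ll\sum_{a,b,c,g\ge1}\frac{\rho(ab)\rho(cg)\rho(ac)\rho(bg)}{abcg}.
\]
The summand is invariant under a transitive group of permutations of $a,b,c,g$, so we may assume that $a$ is the smallest. We drop $\rho(cg)$ and sum over $g$ by \eqref{rho}, to obtain
\begin{align}
\label{sigma} \EE|\Theta_k|^4\ll J\sum_{a\ge1}\frac{s(a)^2}a,\qquad s(a)=\sum_{b\ge a}\frac{\rho(ab)}b.
\end{align}
As $Ze^J\le\sqrt q$, we have $s(a)\ll q^{1/4}/a$, and the terms with $a>q$ contribute $O(1)$. For the others we use \eqref{rho}. This proves the first bound.

For $\Theta_k^\flat$, the same argument gives \eqref{sigma} with $b$ restricted to sifted integers. It remains to show that then $s(a)\ll J/K$. For $a\le b\le Z^{1/4}$ we have $\rho(ab)\le bZ^{-1/2}$, so these terms contribute at most $1\le J/K$. We split the terms with $b>Z^{1/4}$ into dyadic ranges, on each of which $\rho(ab)$ varies by a bounded factor. Since $Z^{1/4}\ge e^{KJ}$, Lemma \ref{elementary}(ii) shows that the sifted integers form a proportion $O(1/K)$ of each range. By \eqref{rho}, these terms contribute $O(J/K)$.
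\endproof

In view of \eqref{goal} and Lemma \ref{generic}, the next lemma completes the proof of Theorem \ref{main}.

\begin{lemma}
We have $\int_{\mathcal B}E(\bx)\,d\bx\ll\LL J^3$.
\end{lemma}
\proof
Consider a box satisfying \eqref{exceptional}, and put $K=\lfloor\frac15\min(k,R-k)\rfloor$. By \eqref{form2}, the integral of $E$ over the box is
\begin{align}
\label{box} \EE\,\omega_\chi^3\,\Theta_{k_1}(\overline\chi)\Theta_{k_2}(\overline\chi)\Theta_{k_3}(\overline\chi)\Theta_{k_4}(\overline\chi).
\end{align}
There are $O(1)$ exceptional boxes with $K<20$. For these, \eqref{box} is $O(\LL J^3)$ by H\"older's inequality and Lemma \ref{energy}.

Let $K\ge20$. We claim that replacing $\Theta_{k_j}$ by $\Theta_{k_j}^\flat$, for $j=2,3,4$ in turn, changes \eqref{box} by a negligible amount. The change at each step has the form
\begin{align}
\label{change} \EE\,\omega_\chi^3\,\big(\Theta_{k_1}(\Theta_{k_j}-\Theta_{k_j}^\flat)F_1F_2\big)(\overline\chi),
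\end{align}
where $F_1$ and $F_2$ are the two remaining factors, sifted or not. We truncate $\Theta_{k_1}$ at $\sqrt q\,e^{kJ}\LL$, and $F_1,F_2$ at
\[
Y=\sqrt q\,e^{-(k-6)J}\LL.
\]

Let $t(v)$ be the least prime factor of $v$ in $(e^{10J},e^{KJ}]$, and let $t(v)=q$ if there is none. The integers that are not sifted correspond bijectively, through $n=pv$, to the pairs $(p,v)$ with $p$ a prime in this interval and $p\le t(v)$. We split $p$ into $O(\LL)$ ranges $(P,2P]$ with $e^{10J}\le P\le e^{KJ}$. In each range, the terms with $v>Y/P$ have $n>Y$ and may be discarded. We separate $p$ from $v$ by the identities
\begin{align*}
w_{k_j}(pv)&=\frac1{2\pi}\int_{I_{k_j}}\int_{\mathbb R}\widetilde W(iu)\Big(\frac{pve^x}{\sqrt q}\Big)^{-iu}du\,dx,\\
\mathbf 1_{p\le t(v)}&=\int_0^1e\big(\gamma(t(v)-p)\big)\sum_{0\le h\le q}e(-\gamma h)\,d\gamma.
\end{align*}
Here $\widetilde W(iu)$ is integrable, and the sum over $h$ has $L^1$ norm $O(\LL)$. Thus $\Theta_{k_j}-\Theta_{k_j}^\flat$ becomes a superposition, of total mass $\LL^{O(1)}$, of products $V_1V_2$. The factors $V_1$ and $V_2$ are Dirichlet polynomials of lengths $2P$ and $Y/P$, whose $n$-th coefficients are bounded by $n^{-1/2}$.

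Put $A=\Theta_{k_1}V_2$ and $B=V_1F_1F_2$. Their lengths are at most
\[
\frac{qe^{6J}\LL^2}P\le qe^{-4J}\LL^2\qquad\text{and}\qquad2PY^2\le2qe^{(K-2k+12)J}\LL^2,
\]
respectively. Since $k\ge5K\ge100$, both are at most $qe^{-J}$. By Lemma \ref{use}, \eqref{change} is negligible, which proves the claim.

For $j=2,3,4$ we have $k_j\ge0$ and $R-k_j-1\ge5K-7\ge4K$. So H\"older's inequality and Lemma \ref{energy} show that \eqref{box} is
\[
\ll(\LL J^3)^{\frac14}\big(\LL J^3K^{-2}\big)^{\frac34}=\LL J^3K^{-\frac32}.
\]
Each value of $K$ arises from $O(1)$ exceptional boxes, and $\sum_KK^{-3/2}$ converges.
\endproof

\end{document}
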